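\documentclass[12pt,notitlepage,tightenlines,onecolumn]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\thesection}{\arabic{section}}

\begin{document}

\title{Long-range order and Sak's criterion in a Luttinger model with power-law hopping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when weak power-law hopping produces long-range order in a one-dimensional quantum liquid.
The system is a Luttinger model with a non-local interaction, whose phase correlations decay with an exponent $\eta<1$, perturbed by hopping of amplitude $J|x-y|^{-\alpha}$.
For $\alpha<3-\eta$ the ground state is ordered for every $J>0$.
For $\alpha>3-\eta$ and small $J$ the correlations still decay algebraically, with an exponent close to $\eta$.
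The threshold is therefore the one given by Sak's criterion, and not the spin-wave value $\alpha=3$.
For $2<\alpha<3-\eta$ we also obtain the exact exponent with which the order parameter vanishes as $J\to0$.
The method applies, without a small coupling, to the two-dimensional XY model with interaction $|x-y|^{-2-\sigma}$.
It shows that this model has a Berezinskii--Kosterlitz--Thouless phase at $\sigma=2$ and for an interval of $\sigma$ below $2$, which has been disputed.
\end{abstract}

\maketitle

\section{Introduction}
\label{Sec:Intro}

Fluctuations prevent a continuous symmetry from being broken in two-dimensional classical systems with short-range forces \cite{MW}.
They have the same effect on one-dimensional quantum liquids at zero temperature \cite{Ha}.
In place of order one finds correlations that decay as $|x|^{-\eta}$, with an exponent that depends on the parameters of the system.
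Forces of sufficiently long range can restore the order.
This has been seen in chains of trapped ions \cite{Feng}, where the couplings approximate a power law $J|x|^{-\alpha}$ with adjustable $\alpha$.
It is natural to ask for which $\alpha$ an arbitrarily weak coupling of this kind is enough.

Spin-wave theory gives the answer $\alpha<3$, since this is where the second moment of the coupling diverges as a power.
A scaling argument gives a different answer.
A bond of length $r$ is weakened by the factor $r^{-\eta}$ describing the correlation between its ends, so its dimensionless strength is $Jr^{3-\alpha-\eta}$.
With $\sigma=\alpha-1$, the resulting threshold $\sigma=2-\eta$ is known as \emph{Sak's criterion} \cite{Sak}.
It was applied to quantum chains in \cite{LAB,LTG,MGG}.
There are thus three ranges to consider:
\begin{enumerate}
\item $\alpha>3$ (short range). Both arguments predict algebraic decay. Bounds of this type go back to McBryan and Spencer \cite{MS}. For classical systems they hold for all $\sigma>2$ \cite{MMR,GV}.
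\item $\alpha<3-\eta$ (long range). Both arguments predict order. Order is known at low temperature \cite{KP,FILS}, and in spin chains whose spin or range is large enough \cite{PBP}. The question is whether it survives as $J\to0$ in this whole range.
\label{case_long}
\item $3-\eta<\alpha\leq3$ (intermediate range). Here the scaling argument predicts algebraic decay, although the second moment diverges. The Mermin--Wagner theorem reaches only the endpoint $\sigma=2$ \cite{Pf}, and it gives no algebraic bound there.
\label{case_mid}
\end{enumerate}

Case~\ref{case_mid} is controversial.
For the two-dimensional XY model, renormalization group arguments predict that the Berezinskii--Kosterlitz--Thouless (BKT) phase persists for $7/4<\sigma<2$ \cite{GDRT}.
Monte Carlo data have instead been taken to show a direct transition to an ordered phase for all $\sigma<2$ \cite{XYZ}.
The rigorous results related to Sak's criterion that we know of concern the long-range side, in Ising and percolation models \cite{AF,Hu}.
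Recent work on quantum chains obtains the crossover from scaling \cite{Ro}.

In this paper we settle cases \ref{case_long} and \ref{case_mid} for the Luttinger model \cite{ML} with a non-local interaction and $\eta<1$.
We prove that weak hopping orders the ground state if $\alpha<3-\eta$ and does not if $\alpha>3-\eta$.
For the XY model with a pure power-law interaction we prove that the BKT phase extends below $\sigma=2$.

We use the Luttinger model in the form given by Langmann, Lebowitz, Mastropietro, and Moosavi \cite{LLMM}, who solved it in an inhomogeneous field.
They conjugate with the exponential of an operator linear in the densities.
This shifts the boson field by a c-number profile, at an exactly known energy cost.
Similar transformations enter our problem twice: the hopping term is a sum of them, and a second family is used to estimate it.
The latter, with a profile that is imaginary and dependent on imaginary time, is the complex translation of \cite{MS}.

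A single shift cannot reach case~\ref{case_mid}, because the usual estimate of its effect on the hopping term contains the divergent second moment.
We show that this effect is bounded by two-point functions of \emph{other} models, with somewhat larger couplings, on shorter scales.
These are estimated by further shifts, and the class of couplings that arises can be controlled.
This makes the weakening of long bonds rigorous.
In case~\ref{case_long} we use infrared bounds \cite{DLS,FILS,KLS}.
The new point there is to apply them to the correlation between a microscopic and a coarse-grained phase, which gives the sharp exponent.

Sec.~\ref{Sec:Results} contains the definitions and the theorems, and Sec.~\ref{Sec:Path} the path measure and the shift.
Order is proved in Sec.~\ref{Sec:Order}.
In Sec.~\ref{Sec:Iteration} we iterate the shift, using an estimate proved in Appendix~\ref{App:Sums}, and in Sec.~\ref{Sec:Stability} we derive the upper bounds.
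Sec.~\ref{Sec:Remarks} lists what remains open.
The XY model is treated in Appendix~\ref{App:XY}.

\section{Formulation and results}
\label{Sec:Results}

We consider right- ($r=+$) and left- ($r=-$) moving fermions on a ring of even integer length $L$.
Their densities are $\rho_r(x)=\,:\!\psi_r^\dagger(x)\psi_r(x)\!:$, we set $\rho=\rho_++\rho_-$, and
\begin{equation}
H_\lambda=\sum_{r=\pm}\int dx :\!\psi_r^\dagger(x)(-irv_F\partial_x)\psi_r(x)\!:
+\,\lambda\int dx\,dy\,V(x-y)\rho(x)\rho(y).
\end{equation}
The Fourier transform $\hat V(p)$ is a fixed real, even, continuous function.
We assume that $\lambda\hat V(p)>-\pi v_F/2$ and that $\hat V(p)=O(|p|^{-1-c})$ for some $c>0$.
The velocity and the Luttinger parameter,
\begin{equation}
v(p)=v_F\sqrt{1+2\lambda\hat V(p)/\pi v_F},\qquad K(p)=v_F/v(p),
\end{equation}
are then bounded above and away from zero.
We choose units in which $v(0)=1$, and we work in the sector where both chiral charges $\int dx\,\rho_\pm(x)$ vanish.

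For a fixed smearing length $\varepsilon>0$, the \emph{phase field} is
\begin{equation}
\theta(x)=\frac{\pi}{L}\sum_{p\neq0}\frac{e^{ipx-\varepsilon|p|/2}}{ip}\bigl(\rho_+(p)-\rho_-(p)\bigr),
\qquad p\in\frac{2\pi}{L}\Z .
\end{equation}
These operators commute with each other.
The unitary $e^{i(\theta(x)-\theta(y))}$ is a transformation of the kind used in \cite{LLMM}, and it moves one unit of charge between $x$ and $y$.
It is the bosonized form of boson hopping, or of the exchange $S_x^+S_y^-$ in a spin chain \cite{Ha,MGG}.
In the ground state of $H_\lambda$ its expectation value decays with the exponent
\begin{equation}
\eta=\eta(0),\qquad \eta(p)=\frac{1}{2K(p)}.
\end{equation}
We assume throughout that $\eta<1$, i.e., $K(0)>1/2$.

For $\alpha>1$ and $J>0$ we add hopping between the integer points of the ring:
\begin{equation}
H=H_\lambda-\sum_{1\le x<y\le L}J_L(x-y)\cos\bigl(\theta(x)-\theta(y)\bigr),
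\qquad
J_L(x)=J\sum_{n\in\Z}|x+nL|^{-\alpha}.
\label{H}
\end{equation}
This operator has a unique ground state $|\Psi\rangle$ (see Sec.~\ref{Sec:Path}).
We study
\begin{equation}
G_L(x)=\langle\Psi|\cos(\theta(x)-\theta(0))|\Psi\rangle,
\qquad
m_L^2=\frac1L\sum_{x=1}^LG_L(x).
\end{equation}
We write $\underline m^2$ and $\overline m^2$ for the lower and upper limits of $m_L^2$ as $L\to\infty$.

\begin{theorem}
\label{Thm:Order}
If $1<\alpha<3-\eta$, then $\underline m^2>0$ for every $J>0$.
If $3-\eta\le\alpha<3$, then $\underline m^2>0$ for all sufficiently large $J$.
\end{theorem}

\begin{theorem}
\label{Thm:Stability}
Let $\alpha>3-\eta$ and $\zeta>0$.
There are $J_0,c,C>0$ such that, for all $J\le J_0$, all $L$, and all integers $1\le|x|\le L/2$,
\begin{equation}
c\,|x|^{-\eta-\zeta}\le G_L(x)\le C|x|^{-\eta+\zeta}.
\end{equation}
In particular, $\overline m^2=0$ for small $J$.
\end{theorem}

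Since $G_L(x)$ increases with $J$ (Lemma~\ref{Lem:Ginibre}), there is a critical coupling above which order sets in.
It is zero for $\alpha<3-\eta$, and it is positive and finite for $3-\eta<\alpha<3$.
For example, if $\lambda=0$ the threshold is $\alpha=5/2$.
Below the threshold, our upper and lower bounds match at the level of exponents:

\begin{theorem}
\label{Thm:Exponent}
If $2<\alpha<3-\eta$, then
\begin{equation}
\lim_{J\to0}\frac{\log\underline m^2}{\log J}=\lim_{J\to0}\frac{\log\overline m^2}{\log J}=\frac{\eta}{3-\alpha-\eta}.
\end{equation}
\end{theorem}

Our last result concerns the XY model on $\Z^2$.
It has angles $\theta_x\in\R/2\pi\Z$ and the formal Gibbs weight
\begin{equation}
\exp\Bigl(\beta\sum_{\{x,y\}}|x-y|^{-2-\sigma}\cos(\theta_x-\theta_y)\Bigr).
\label{XY}
\end{equation}

\begin{theorem}
\label{Thm:XY}
For every $\beta_1<\infty$ there are $t>0$ and $C<\infty$ with the following property.
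If $\beta\le\beta_1$ and $\sigma\ge2-t/4$, then every Gibbs state of \eqref{XY} satisfies
\begin{equation}
|\langle\cos(\theta_x-\theta_y)\rangle|\le C|x-y|^{-t/2}\qquad\forall x\ne y.
\end{equation}
\end{theorem}

To interpret this, recall the theorem of Fr\"ohlich and Spencer \cite{FS}.
It gives a $\beta_0$ such that the nearest-neighbor XY model satisfies $\langle\cos(\theta_x-\theta_y)\rangle\ge c|x-y|^{-1}$ for $\beta\ge\beta_0$.
By Ginibre's inequality \cite{Gi}, the same lower bound holds for \eqref{XY} with free boundary conditions.
Now take $\beta_1>\beta_0$ and $2-t/4\le\sigma\le2$.
For all $\beta\in[\beta_0,\beta_1]$ the correlations lie between two power laws, the susceptibility is infinite, and there is no long-range order.
This is a BKT phase.
If $\sigma<2$, the model is also ordered at lower temperatures \cite{KP}, so that all three phases predicted in \cite{GDRT} occur.

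\section{Path measure and shift transformation}
\label{Sec:Path}

We recall the solution of the Luttinger model \cite{ML}, in the form given in \cite[Sec.~3]{LLMM}.
In our sector, a unitary Bogoliubov transformation maps $H_\lambda$ to $\sum_{p\ne0}v(p)|p|b_p^\dagger b_p$ plus a constant, where the $b_p$ are boson annihilation operators.
It multiplies $\rho_+(p)-\rho_-(p)$ by $K(p)^{-1/2}$.
In the Schr\"odinger representation in which these combinations are diagonal, $H_\lambda$ therefore generates a stationary Gaussian process with
\begin{equation}
\mathbb E\,\theta(x,\tau)\theta(0,0)=\frac{\pi}{L}\sum_{p\ne0}\frac{\eta(p)}{|p|}e^{ipx-\varepsilon|p|-v(p)|p||\tau|}.
\label{cov}
\end{equation}
The hopping term is a bounded multiplication operator.
Hence $H$ has discrete spectrum and a positivity improving semigroup.
Its ground state is unique and overlaps that of $H_\lambda$; see \cite{Si} for these standard facts.

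Let $X=(\Z/L\Z)\times\R$, with its Euclidean distance and its natural measure $dw$.
A \emph{bond} is a pair $b=\{w,w'\}$ of distinct points of $X$ with equal times, and $|b|=|w-w'|$.
For a function $a$ on $X$ we write $a_b=a(w)-a(w')$; the sign will never matter.
Let $\cJ$ be the measure on bonds that gives $\{(x,\tau),(y,\tau)\}$ the weight $J_L(x-y)\,d\tau$.

A \emph{coupling} is a bounded measurable function $f\ge0$ on bonds that vanishes for large $|\tau|$.
We let $\langle\cdot\rangle_f$ be the expectation in the Gaussian measure reweighted by
\begin{equation}
\exp\int f(b)\cos\theta_b\,\cJ(db).
\end{equation}
By the Feynman--Kac formula, $G_L(x)$ is the limit as $T\to\infty$ of $\langle\cos(\theta(x,0)-\theta(0,0))\rangle_f$ with $f=1_{|\tau|\le T}$.

Only equal-time differences of $\theta$ occur.
We therefore need the spectral density on $X$ only for lattice momenta $k\in(-\pi,\pi]$ with $k\ne0$, where it equals
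\begin{equation}
\hat C(k,\omega)=\sum_{p\in k+2\pi\Z}\frac{2\pi\eta(p)v(p)e^{-\varepsilon|p|}}{\omega^2+v(p)^2p^2}.
\end{equation}
Put $D(k)=4\sin^2(k/2)$ and let $0<\eta_-<\eta<\eta_+$.
There is a constant $A$, independent of $L$, such that
\begin{align}
\hat C(k,\omega)&\le\frac{2\pi\eta_+}{\omega^2+D(k)+\mu}+\frac{A}{\omega^2+1},
\label{Cupper}\\
\hat C(k,\omega)^{-1}&\le\bigl(\omega^2+D(k)\bigr)\Bigl(\frac1{2\pi\eta_-}+AD(k)\Bigr),
\label{Clower}
\end{align}
provided $\mu>0$ is small enough depending on $L$.
Indeed, the term $p=k$, multiplied by $\omega^2+D(k)$, is bounded above and away from zero.
It tends to $2\pi\eta$ as $k\to0$, uniformly in $\omega$.
The other terms are positive and their sum is $O((1+\omega^2)^{-1})$.

We use the following form of Ginibre's inequality \cite{Gi,FP}.

\begin{lemma}
\label{Lem:Ginibre}
Reweight a centered Gaussian vector $(\phi_0,\dots,\phi_N)$ by $\exp\sum_jJ_j\cos\phi_j$, where $J_j\ge0$.
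Then $\langle\cos\phi_0\rangle$ is nondecreasing in each $J_j$.
It is nonincreasing in the covariance matrix, in the sense of quadratic forms.
\end{lemma}

\begin{proof}
Take two independent copies $\phi,\phi'$ and set $\phi^\pm=(\phi\pm\phi')/2$.
Before reweighting, these are independent and identically distributed.
Their joint weight is $\exp(2\sum_jJ_j\cos\phi_j^+\cos\phi_j^-)$, and $\cos u(\phi)-\cos u(\phi')=-2\sin u(\phi^+)\sin u(\phi^-)$ for any linear form $u$.
Expanding the exponential writes the covariance of $\cos\phi_0$ and $\cos u(\phi)$ as a sum of squares.
This proves the first claim.
Taking $u$ small shows that the covariance of $\cos\phi_0$ and $u(\phi)^2$ is nonpositive.
Linear interpolation of the inverse matrices then gives the second claim for invertible covariances, and the general case follows by continuity.
\end{proof}

The lemma extends to our path measures by Riemann sums in $\tau$.

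We now turn to the shift.
As in \cite[Sec.~4]{LLMM}, but with density and current exchanged, conjugation with $e^{i\int a\rho}$ adds a c-number profile to $\theta$.
For a time-dependent profile this is a translation of the Gaussian measure.
Its cost is
\begin{equation}
Q(a)=\frac1{2L}\sum_{k\ne0}\int\frac{d\omega}{2\pi}\frac{|\hat a(k,\omega)|^2}{\hat C(k,\omega)}.
\end{equation}

\begin{lemma}
\label{Lem:Shift}
Let $f$ be a coupling, $\{y,z\}$ a bond, and $a$ a real Lipschitz function on $X$ with compact support. Then
\begin{equation}
\bigl|\langle e^{i(\theta(y)-\theta(z))}\rangle_f\bigr|
\le e^{-a(y)+a(z)+Q(a)}
\Bigl\langle\exp\int(\cosh a_b-1)f(b)\cos\theta_b\,\cJ(db)\Bigr\rangle_f .
\label{shift}
\end{equation}
\end{lemma}

\begin{proof}
Let $F(\theta)$ be the product of the observable and the weight.
For real $c$, the Cameron--Martin formula gives
$\mathbb E F(\theta)=\mathbb E[F(\theta+ca)e^{-cY-c^2Q(a)}]$,
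where $Y$ is a real Gaussian variable.
The right side is entire in $c$, so we may set $c=i$.
Now take absolute values, as in \cite{MS}, and use $\operatorname{Re}\cos(\theta_b+ia_b)=\cos\theta_b\cosh a_b$.
\end{proof}

\section{Long-range order: Proof of Theorem~\ref{Thm:Order}}
\label{Sec:Order}

By Lemma~\ref{Lem:Ginibre}, $m_L^2$ is nonincreasing in $\alpha$.
Since $3-\eta>2$, it suffices to treat $2<\alpha<3$.
Constants in this section do not depend on $J$, $L$, or $\mu$.

\subsection{A reflection positive comparison model}

On $L^2(\R^{2L})$, with coordinates $\xi_x$ and $\chi_x$, consider
\begin{multline}
\tilde H=\sum_x\Bigl(-\pi\eta_+\partial_{\xi_x}^2+\frac{(\xi_{x+1}-\xi_x)^2+\mu\xi_x^2}{4\pi\eta_+}-\frac A2\partial_{\chi_x}^2+\frac{\chi_x^2}{2A}\Bigr)\\
+\frac12\sum_{x<y}J_L(x-y)|S_x-S_y|^2 .
\end{multline}
Here $S_x\in\R^2$ is the unit vector with angle $\xi_x+\chi_x$.
Let $\Omega$ be the unique ground state, $\tilde E$ its energy, and $\langle\cdot\rangle$ the expectation in $\Omega$.
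For $J=0$, the spectral density of $\xi+\chi$ is the right side of \eqref{Cupper}.
Lemma~\ref{Lem:Ginibre} therefore gives
\begin{equation}
m_L^2\ge\Bigl\langle\Bigl|\frac1L\sum_xS_x\Bigr|^2\Bigr\rangle .
\label{compare}
\end{equation}

Let $\hat S_k=L^{-1/2}\sum_xe^{-ikx}S_x$ and $E(k)=\sum_{x\ne0}J_L(x)(1-\cos kx)$.
Note that $E(k)\ge cJ|k|^{\alpha-1}$.
For $k\neq0$ the vector $\hat S_k\Omega$ is orthogonal to $\Omega$, by translation invariance.
We have the infrared bound
\begin{equation}
\langle\hat S_k\Omega,(\tilde H-\tilde E)^{-1}\hat S_k\Omega\rangle\le E(k)^{-1},
\label{IR}
\end{equation}
where the two components are summed.

This follows from the argument of \cite{FILS,KLS}, which we recall.
For $h_x\in\R^2$, let $\tilde H(h)$ be obtained by replacing $S_x$ with $S_x-h_x$, and put $Z(h)=\operatorname{Tr}e^{-\beta\tilde H(h)}$.
For $0<x<L$, the function $J_L(x)$ is a positive superposition of the functions $q^x+q^{L-x}$ with $0<q<1$.
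Hence the matrix $J_L(x+y-1)$, $1\le x,y\le L/2$, is positive semidefinite.
The Schwarz inequality in the path integral then gives $Z(h)^2\le Z(h^+)Z(h^-)$ for each reflection between sites.
Here $h^\pm$ are the symmetric extensions of the two halves of $h$.

The maximum of $Z$ is attained, since $Z$ depends only on differences of $h$ and vanishes when they diverge.
Choose a maximizer with the fewest unequal pairs of neighbors.
Reflecting between such a pair would produce a maximizer with fewer, so this maximizer is constant.
Thus $Z(h)\le Z(0)$, and letting $\beta\to\infty$ gives $\tilde H(h)\ge\tilde E$.
Second-order perturbation theory in $h$ yields \eqref{IR}.

\subsection{A mixed sum rule}

Fix an integer $w\ge1$, and let $O_x\in\R^2$ be the unit vector with angle
\begin{equation}
\bar\xi_x=w^{-1}(\xi_x+\dots+\xi_{x+w-1}).
\end{equation}
For $J=0$ and large $L$, the variance of $\xi_0+\chi_0-\bar\xi_0$ is at most
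\begin{equation}
C+\int_{-\pi}^{\pi}\frac{dk}{2\pi}\,\frac{\pi\eta_+}{\sqrt{D(k)}}
\min\Bigl(w|k|,1+\frac{\pi}{w|k|}\Bigr)^2\le\eta_+\log w+C'.
\end{equation}
By Lemma~\ref{Lem:Ginibre} it follows that, for every $J$,
\begin{equation}
\frac1L\sum_k\langle\hat S_k\Omega,\hat O_k\Omega\rangle=\langle S_0\cdot O_0\rangle\ge c\,w^{-\eta_+/2}.
\label{sumrule}
\end{equation}
The term $k=0$ on the left is at most $m_L$, by \eqref{compare}.

To bound the other terms, put $\Gamma(k)=\langle\hat O_k\Omega,(\tilde H-\tilde E)\hat O_k\Omega\rangle$.
Integration by parts gives
\begin{equation}
\Gamma(k)=\pi\eta_+\sum_y\langle|\partial_{\xi_y}\hat O_k|^2\rangle
=\frac{\pi\eta_+}{L}\sum_y\Bigl\langle\Bigl|\frac1w\sum_{x=y-w+1}^{y}e^{-ikx}O_x\Bigr|^2\Bigr\rangle .
\end{equation}
Hence $\Gamma(k)\le\pi\eta_+$, and $L^{-1}\sum_k\Gamma(k)=\pi\eta_+/w$ by Parseval's identity.
The Schwarz inequality and \eqref{IR} give
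\begin{equation}
|\langle\hat S_k\Omega,\hat O_k\Omega\rangle|\le\sqrt{\Gamma(k)/E(k)}\qquad(k\ne0).
\end{equation}
We use the first property of $\Gamma$ for $|k|\le1/w$.
For $|k|>1/w$ we use the second, together with the Schwarz inequality in $k$.
As $L\to\infty$, the terms $k\ne0$ in \eqref{sumrule} thus contribute at most
\begin{equation}
\frac{C}{\sqrt J}\Bigl[\int_0^{1/w}k^{(1-\alpha)/2}dk+\Bigl(\frac1w\int_{1/w}^\infty k^{1-\alpha}dk\Bigr)^{1/2}\Bigr]
\le\frac{C'}{\sqrt J}\,w^{-(3-\alpha)/2}.
\end{equation}
We have shown that, for every $w\ge1$,
\begin{equation}
\underline m\ge c\,w^{-\eta_+/2}-CJ^{-1/2}w^{-(3-\alpha)/2}.
\end{equation}
For $w=1$ and large $J$ this is positive.
If $\alpha<3-\eta$, we choose $\eta_+<3-\alpha$.
The right side is then positive for any $J$, once $w^{3-\alpha-\eta_+}$ is a large multiple of $1/J$.
This proves Theorem~\ref{Thm:Order}, and it also gives
\begin{equation}
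\underline m^2\ge c\,J^{\eta_+/(3-\alpha-\eta_+)}\qquad(J\le1).
\label{mlower}
\end{equation}

\section{Iterated shift transformations}
\label{Sec:Iteration}

From now on $\ell$ ranges over $1,2,4,\dots$.
Let $\cJ(w,dw')$ be the weight of the bonds from a point $w$.
Suppose $\alpha>2$, and set $\sigma=\min(\alpha-1,2)$.
For every ball $\mathcal B$ of radius $r\in[1,\infty]$ we have
\begin{equation}
\cJ\bigl(w,\{w'\in\mathcal B:\ell\le|w-w'|<2\ell\}\bigr)\le J_*\ell^{-\sigma}\min(1,r/\ell),
\label{row}
\end{equation}
where $J_*$ is a constant multiple of $J$.
This section uses only \eqref{shift}, \eqref{row}, and the fact that balls of radius $r\geq1$ have measure $O(r^2)$.

Fix $0<t<1$, a number $\delta>0$ with $1+5\delta\le\sigma$, and scales
\begin{equation}
R_{j+1}=R_j^{1+\delta},\qquad R_0^\delta\ge4 .
\end{equation}
In this section, constants denoted $C$ depend only on $\delta$.

\subsection{Admissible couplings}

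For points $y,z$ with $|y-z|\ge2R_{j+1}$, the \emph{profile of level $j$} with centers $y,z$ is
\begin{equation}
u_j(w)=\varphi_j(|w-y|)-\varphi_j(|w-z|),\qquad
\varphi_j(d)=t\log\frac{R_{j+1}}{\min(\max(d,R_j),R_{j+1})}.
\end{equation}
An \emph{envelope of level $n$} is a function on bonds of the form
\begin{equation}
F(b)=\prod_{j\ge n}\Bigl(1+2^{j+3}\min(1,|b|/R_j)^2\Bigr)e^{|(u_j)_b|}.
\label{envelope}
\end{equation}
Here each $u_j$ is either zero or a profile of level $j$, and the centers may depend on $j$.
A coupling is \emph{$n$-admissible} if it is bounded by an envelope of level $n$.
It is then also $m$-admissible for all $m\le n$.
A coupling $f\le1$ is admissible at every level.
We define
\begin{equation}
\mathcal G_n=\sup\bigl|\langle e^{i(\theta(y)-\theta(z))}\rangle_f\bigr|,
\end{equation}
where the supremum is over all $n$-admissible $f$ and all bonds with $|y-z|\ge2R_n$.
We set $\mathcal G_n=0$ if there is no such bond.

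An envelope can be very large on individual bonds, but not on average.
The following is proved in Appendix~\ref{App:Sums}.

\begin{lemma}
\label{Lem:Sums}
Let $F$ be an envelope of level $k$.
Then $F(b)\le C$ for $|b|<2R_0$.
For all $w$ and all $\ell\ge R_0$,
\begin{equation}
\int_{\ell\le|w-w'|<2\ell}F(\{w,w'\})\,\cJ(w,dw')\le BJ_*\ell^{-\sigma+4\delta t}(1+\ell/R_k)^t,
\label{sums}
\end{equation}
where $B$ depends only on $\delta$ and on the product $t\log R_0$.
\end{lemma}

\subsection{The inductive step}

Let $f$ be $n$-admissible and let $\{y,z\}$ be a bond with $|y-z|\ge2R_n$.
We shift by
\begin{equation}
a(w)=h(|w-y|)-h(|w-z|)+\sum_{j=0}^{n-1}u_j(w),
\label{profile}
\end{equation}
where all the $u_j$ have centers $y,z$.
The Lipschitz function $h$ vanishes on $[r_0,\infty)$ for some $r_0\le R_0$.
It is needed only in Appendix~\ref{App:XY}; for the Luttinger model we take $h=0$ and $r_0=0$.
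Let $d(b)$ be the distance from $\{y,z\}$ to the nearer end of $b$, and put
\begin{equation}
I=\int_{d(b)<r_0}(\cosh a_b-1)f(b)\,\cJ(db).
\end{equation}

\begin{lemma}
\label{Lem:Step}
Let $g>0$ and $0<\gamma\le1$, and suppose that $\mathcal G_m\le gR_m^{-\gamma}$ for all $m<n$.
Set
\begin{equation}
\kappa=2-\sigma+5\delta t-(1-\delta)\gamma,\qquad
\Sigma_n=\sum_{\ell\le2R_0}\ell^{2-\sigma}+Bg\sum_{\ell\le R_n}\ell^\kappa .
\end{equation}
Then
\begin{equation}
\log\bigl|\langle e^{i(\theta(y)-\theta(z))}\rangle_f\bigr|
\le-\bigl(2t-Ct^2J_*\Sigma_n\bigr)\log\frac{R_n}{R_0}+Q(a)-2h(0)+I .
\label{step}
\end{equation}
\end{lemma}

\begin{proof}
We have $a(y)-a(z)=2h(0)+2t\log(R_n/R_0)$, so it remains to estimate the last factor in \eqref{shift}.
On bonds with $d(b)<r_0$ we use $\cos\theta_b\le1$, which gives $I$.
If $n=0$, then $a_b=0$ on all other bonds and we are done.
Assume therefore that $n\ge1$.

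On the other bonds $h$ does not contribute, and $a_b=0$ if $d(b)\ge R_n$.
With $\bar d=\max(d(b),R_0)$ they satisfy
\begin{equation}
|a_b|\le2t\log(1+|b|/\bar d).
\label{ab}
\end{equation}
To integrate over these bonds, we first fix the end $w$ that is nearer to $\{y,z\}$.
Then $\bar d$ is a function of $w$, and
\begin{equation}
\int_{\bar d<R_n}\bar d^{-2}\,dw\le C\log(R_n/R_0).
\label{volume}
\end{equation}
We use repeatedly that $\cosh x-1\le\min(1,x^2)e^{|x|}$.

\emph{Short bonds.}
If $|b|<2R_0$, we again use $\cos\theta_b\le1$.
By \eqref{ab} and Lemma~\ref{Lem:Sums}, $(\cosh a_b-1)f(b)\le Ct^2|b|^2/\bar d^2$.
With \eqref{row} and \eqref{volume}, this gives the first sum in $\Sigma_n$.

\emph{Separation of scales.}
Divide the remaining bonds into the sets $\Lambda_k$, $0\le k<n$, defined by $R_k\le\bar d<R_{k+1}$.
Put
\begin{equation}
Y_k=\int_{\Lambda_k}(\cosh a_b-1)f\cos\theta_b\,d\cJ,\qquad
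f_k=f\cdot\bigl(1+2^{k+1}(\cosh a_b-1)1_{\Lambda_k}\bigr).
\end{equation}
Reweighting $\langle\cdot\rangle_f$ by $\exp(2^{k+1}Y_k)$ produces $\langle\cdot\rangle_{f_k}$.
H\"older's inequality and the convexity of $x\mapsto\log\langle e^{xY_k}\rangle_f$ give
\begin{equation}
\log\Bigl\langle\exp\sum_kY_k\Bigr\rangle_f
\le\sum_k2^{-k-1}\log\bigl\langle\exp(2^{k+1}Y_k)\bigr\rangle_f
\le\sum_k\langle Y_k\rangle_{f_k}.
\label{holder}
\end{equation}

For $b\in\Lambda_k$, the profiles of level below $k$ vanish at both ends of $b$.
Hence $|a_b|\le\sum_{k\le j<n}|(u_j)_b|$.
Also $|a_b|\le2|b|/R_k$ by \eqref{ab}, so that
\begin{equation}
1+2^{k+1}(\cosh a_b-1)\le\bigl(1+2^{k+3}\min(1,|b|/R_k)^2\bigr)e^{|a_b|}.
\end{equation}
Extend the envelope of $f$ to an envelope $F_k$ of level $k$, using the profiles $u_k,\dots,u_{n-1}$ from \eqref{profile}.
We have just shown that $f_k\le F_k$ everywhere, and that $e^{|a_b|}f\le F_k$ on $\Lambda_k$.
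In particular, $f_k$ is $k$-admissible.

\emph{Long bonds.}
Let $b\in\Lambda_k$ with $\ell\le|b|<2\ell$, so that $\ell>R_0$.
Let $m\le k$ be the largest index with $2R_m\le|b|$.
Then $R_{m+1}\ge\min(\ell/2,\bar d)$.
Since $f_k$ is $m$-admissible and $m<n$, the hypothesis gives
\begin{equation}
|\langle\cos\theta_b\rangle_{f_k}|\le\mathcal G_m\le2g\min(\ell,\bar d)^{-(1-\delta)\gamma}.
\end{equation}
We combine this with $(\cosh a_b-1)f\le a_b^2F_k$, with \eqref{ab}, and with \eqref{sums}.
For fixed $w$, the bonds of length between $\ell$ and $2\ell$ then contribute to $\langle Y_k\rangle_{f_k}$ at most
\begin{equation}
Ct^2BJ_*g\,\log^2(1+2\ell/\bar d)\,\ell^{-\sigma+4\delta t}(1+\ell/R_k)^t\min(\ell,\bar d)^{-(1-\delta)\gamma}.
\label{term}
\end{equation}

Recall that $R_k\le\bar d<R_k^{1+\delta}$.
If $\ell\le\bar d$, then $(1+\ell/R_k)^t\le2\ell^{\delta t}$, and \eqref{term} is at most $Ct^2BJ_*g\,\bar d^{-2}\ell^\kappa$.
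If $\ell>\bar d$, then $(1+\ell/R_k)^t\le2\bar d^{\delta t}(\ell/\bar d)^t$, and \eqref{term} is at most
\begin{equation}
Ct^2BJ_*g\,\bar d^{\kappa-2}\,(\ell/\bar d)^{-\sigma+t+4\delta t}\log^2(1+2\ell/\bar d).
\end{equation}
The exponent of $\ell/\bar d$ is at most $-\delta$, so these terms sum to at most $Ct^2BJ_*g\,\bar d^{\kappa-2}$.
The total for fixed $w$ is therefore at most $Ct^2BJ_*g\,\bar d^{-2}\sum_{\ell\le R_n}\ell^\kappa$.
Inserting this in \eqref{holder} and using \eqref{volume} gives the second sum in $\Sigma_n$.
\end{proof}

\section{Stability of the Luttinger liquid: Proofs of Theorems~\ref{Thm:Stability} and~\ref{Thm:Exponent}}
\label{Sec:Stability}

In both theorems $\alpha>2$, so Sec.~\ref{Sec:Iteration} applies for small $\delta$.
We take $h=0$, $r_0=0$, $t=\eta_-<\eta$, and $\gamma=(1-\delta)t$.

We first compute the cost of the shift \eqref{profile}.
Let $\nabla a$ consist of the forward difference in $x$ and the derivative in $\tau$.
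By \eqref{Clower},
\begin{equation}
Q(a)\le\sum_x\int d\tau\Bigl(\frac{|\nabla a(x,\tau)|^2}{4\pi t}+\frac A2|\nabla a(x+1,\tau)-\nabla a(x,\tau)|^2\Bigr).
\end{equation}
As a function of two real variables, $a$ has a gradient of length $t/d$ at distance $d\in(R_0,R_n)$ from either center, and zero gradient elsewhere.
The two annuli are disjoint, and they do not wrap around the ring since $R_n\le L/4$.
Thus $\sum_x\int d\tau\,|\nabla a|^2=4\pi t^2\log(R_n/R_0)+O(1)$.
The difference of gradients is $O(d^{-2})$, except within a bounded distance of the boundary circles, where it is $O(d^{-1})$.
Its square therefore has a bounded integral.
Consequently
\begin{equation}
Q(a)\le t\log(R_n/R_0)+C_0,
\end{equation}
with $C_0\ge0$ independent of $n$, $L$, and $J$.

Set $g=e^{C_0}R_0^\gamma$, so that $\mathcal G_0\le1\le gR_0^{-\gamma}$.
Since $\Sigma_n$ increases with $n$, induction with Lemma~\ref{Lem:Step} shows that
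\begin{equation}
\mathcal G_n\le gR_n^{-\gamma}\qquad\text{whenever}\qquad CtJ_*\Sigma_n\le\delta .
\label{closed}
\end{equation}
For such $n$ we obtain $G_L(x)\le gR_n^{-\gamma}$ for all $2R_n\le|x|\le L/2$.
Note that
\begin{equation}
\kappa=2-\sigma+5\delta t-(1-\delta)^2t\ \longrightarrow\ 2-\sigma-\eta
\qquad\text{as } t\uparrow\eta,\ \delta\downarrow0 .
\end{equation}

Suppose that $\alpha>3-\eta$.
Choose $t$ and $\delta$ such that $\kappa<0$ and $(1-\delta)^2t\ge\eta-\zeta$.
Then $\Sigma_n$ is bounded, and for small $J$ the bound \eqref{closed} holds for all $n$.
Given $|x|\ge2R_0$, take the largest $n$ with $2R_n\le|x|$.
It satisfies $R_n\ge(|x|/2)^{1-\delta}$, which gives the upper bound in Theorem~\ref{Thm:Stability}.
For the lower bound, Lemma~\ref{Lem:Ginibre} and \eqref{cov} give
\begin{equation}
G_L(x)\ge\exp\Bigl(-\frac{2\pi}{L}\sum_{p>0}\eta(p)e^{-\varepsilon p}\frac{1-\cos px}{p}\Bigr)\ge c|x|^{-\eta-\zeta},
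\end{equation}
since $\eta(p)$ is bounded and continuous at zero.
This proves Theorem~\ref{Thm:Stability}.

Suppose instead that $2<\alpha\le3-\eta$.
Then $\kappa>0$, and the condition in \eqref{closed} holds as long as $JR_n^\kappa\le c$, for a suitable $c>0$.
For small $J$, the largest such $n$ has $R_n\ge(c/J)^{(1-\delta)/\kappa}$.
The distances below $2R_n$ do not contribute to $m_L^2$ as $L\to\infty$, and hence
\begin{equation}
\overline m^2\le C'J^{(1-\delta)^2t/\kappa}.
\label{mupper}
\end{equation}
Let $t\uparrow\eta$ and $\delta\downarrow0$ in \eqref{mupper}, and $\eta_+\downarrow\eta$ in \eqref{mlower}.
For $\alpha<3-\eta$ both exponents tend to $\eta/(3-\alpha-\eta)$.
This proves Theorem~\ref{Thm:Exponent}.

\section{Concluding remarks}
\label{Sec:Remarks}

We showed that weak power-law hopping orders a Luttinger liquid below $\alpha=3-\eta$ and leaves it critical above this value.
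The two proofs are independent, and both lead to the length $J^{-1/(3-\alpha-\eta)}$ at which the hopping becomes strong.
The upper bound makes the mechanism explicit: in the cost of a shift, a bond of length $r$ counts only in proportion to the correlation between its ends.
This is the picture behind the self-consistent and renormalization group treatments in \cite{LTG,MGG,GDRT}.

Several questions are not answered here.
At $\alpha=3-\eta$, the bound \eqref{mupper} shows that $\overline m^2$ vanishes faster than any power of $J$, but we do not decide whether it is positive.
We have not treated $\eta\ge1$.
Theorems~\ref{Thm:Order}--\ref{Thm:Exponent} concern the Hamiltonian \eqref{H}, and we do not derive it from a microscopic spin chain.

For the XY model, the interval of $\sigma$ obtained in Theorem~\ref{Thm:XY} is very short.
The theorem excludes the scenario in which the BKT phase is absent for all $\sigma<2$.
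It does not reach the predicted endpoint $\sigma=7/4$, and it says nothing about the particular values of $\sigma$ below $2$ used in simulations.

\appendix

\section{Sums over bonds}
\label{App:Sums}

\begin{proof}[Proof of Lemma~\ref{Lem:Sums}]
A profile of level $j$ is supported in two balls of radius $R_{j+1}$, and it satisfies
\begin{equation}
|u_j|\le t\log(R_{j+1}/R_j),\qquad|(u_j)_b|\le2|b|/R_j .
\label{uprops}
\end{equation}

Suppose that $|b|<R_{i+1}$.
For $j\ge i+2$ we have $|b|/R_j\le R_{j-1}^{-\delta}\le4^{-(1+\delta)^{j-1}}$.
Therefore
\begin{equation}
\prod_{j\ge0}\bigl(1+2^{j+3}\min(1,|b|/R_j)^2\bigr)\le C\prod_{j=0}^{i+1}2^{j+4}\le C\,2^{(i+5)^2}.
\label{product}
\end{equation}
Since $R_{j+1}\ge4R_j$, we also have $\sum_{j>i}|(u_j)_b|\le3$.
If $|b|<2R_0$, we may take $i=0$, and $|(u_0)_b|\le4$.
This proves the first claim.

Now let $\ell\ge R_0$, and let $i$ be the largest index with $R_i\le2\ell$.
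All bonds in \eqref{sums} have $|b|<R_{i+1}$, so it remains to treat the profiles with $k\le j\le i$.
For these we use $|(u_j)_b|\le|u_j(w)|+|u_j(w')|$.
At the fixed end, the first bound in \eqref{uprops} telescopes:
\begin{equation}
\exp\sum_{j=k}^i|u_j(w)|\le\max(1,R_{i+1}/R_k)^t\le C\ell^{\delta t}(1+\ell/R_k)^t .
\end{equation}

At the other end, let $j\in[k,i]$ be the smallest index with $u_j(w')\ne0$.
The corresponding exponential is at most $(R_{i+1}/R_j)^t$, and $w'$ lies in one of two balls of radius $R_{j+1}$.
By \eqref{row} and $\min(1,x)\le x^t$, the integral of this exponential over such $w'$ is at most
\begin{equation}
2J_*\ell^{-\sigma}\Bigl(\frac{R_{j+1}}{\ell}\Bigr)^t\Bigl(\frac{R_{i+1}}{R_j}\Bigr)^t\le CJ_*\ell^{-\sigma+2\delta t}.
\end{equation}
The points $w'$ for which there is no such index contribute at most $J_*\ell^{-\sigma}$.
Summing over $j$ and using \eqref{product}, we bound the left side of \eqref{sums} by
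\begin{equation}
C(i+2)\,2^{(i+5)^2}J_*\ell^{-\sigma+3\delta t}(1+\ell/R_k)^t .
\end{equation}
Finally,
\begin{equation}
(2\ell)^{\delta t}\ge R_i^{\delta t}=\exp\bigl(\delta(1+\delta)^i\,t\log R_0\bigr).
\end{equation}
Hence $C(i+2)2^{(i+5)^2}\le B\ell^{\delta t}$ for all $i$, with $B$ depending only on $\delta$ and $t\log R_0$.
\end{proof}

\section{The two-dimensional XY model: Proof of Theorem~\ref{Thm:XY}}
\label{App:XY}

We replace $X$ by $\Z^2$, call every pair of distinct sites a bond, and set $\cJ(b)=\beta|b|^{-2-\sigma}$.
Then \eqref{row} holds with $J_*$ a constant multiple of $\beta_1$.
If $\sigma>2$, it also holds with $\sigma$ replaced by $2$.
In the estimates below we may therefore assume that $2-t/4\le\sigma\le2$.

Fix a Gibbs state.
A coupling is now a bounded function $f\ge0$ that equals $1$ on all bonds not meeting some finite set.
We define $\langle\cdot\rangle_f$ by reweighting the Gibbs state with the bounded factor $\exp\sum_b(f(b)-1)\cJ(b)\cos\theta_b$.
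Condition on the angles outside a finite set containing $y$, $z$, and the support of $a$, and move the contours of the remaining periodic integrals by $ia$.
This gives \eqref{shift} with $Q=0$.
The couplings $f_k$ in the proof of Lemma~\ref{Lem:Step} are again of the permitted form.
Thus all of Sec.~\ref{Sec:Iteration} applies.

There is no small parameter to start the induction.
Instead we use the inner profile $h$ to make $\mathcal G_0$ small.
Doubly logarithmic profiles of this kind are familiar from proofs of the Mermin--Wagner theorem at the borderline range; cf.\ \cite{Pf,MMR}.
Let $\delta=1/100$, so that constants denoted $C$ are absolute.
For $s\in(0,1/16]$ and large $R_0$, both to be fixed below, put
\begin{equation}
t=\gamma=\frac{s}{\log R_0},\qquad r_0=R_0^{1/4},\qquad
h(d)=s\log\frac{\log r_0}{\log\min(\max(d,e),r_0)} .
\end{equation}
Since $t\log R_0=s$, the constant $B$ does not depend on $R_0$.
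We also note that $\ell^{2-\sigma}\le2$ for $\ell\le2R_0$, and that $\kappa\le-t/2$.
Hence $\Sigma_n\le C(\log R_0+Bg/t)$, and
\begin{equation}
Ct^2J_*\Sigma_n\le C_1tJ_*(s+Bg)
\label{XYcost}
\end{equation}
with an absolute constant $C_1$.

Next we estimate $I$.
Let $d(b)<r_0$, and set $\tilde d=\max(d(b),e)$.
At all radii beyond $\tilde d$, the radial function in \eqref{profile} has slope at most $s/\log\tilde d$ in absolute value, with respect to the logarithm of the radius.
Therefore $|a_b|\le(2s/\log\tilde d)\log(1+|b|/\tilde d)$, and
\begin{equation}
\cosh a_b-1\le\frac{4s^2}{\log^2\tilde d}\,\log^2(1+|b|/\tilde d)\,(1+|b|/\tilde d)^{1/8}.
\end{equation}
For $|b|<2R_0$ we have $f\le C$.
By \eqref{row}, such bonds contribute at most $CJ_*s^2/(\tilde d^2\log\tilde d)$ for each position of the nearer end.
Their total is at most $C_2J_*s^2\log\log r_0$, with $C_2$ absolute.
For the longer bonds we use \eqref{sums} with $k=0$.
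They contribute at most $CBJ_*/R_0$ for each of the $O(r_0^2)$ positions.
Thus
\begin{equation}
I-2h(0)\le-(2s-C_2J_*s^2)\log\log r_0+CBJ_*R_0^{-1/2}.
\label{XYinner}
\end{equation}

We now fix the parameters in order.
First choose $s$ such that $C_1J_*s\le1/2$ and $C_2J_*s\le1$; this determines $B$.
Then choose $g$ such that $C_1J_*Bg\le1/2$.
The right side of \eqref{XYcost} is then at most $t$.
The right side of \eqref{XYinner} tends to $-\infty$ as $R_0\to\infty$, so we may choose $R_0$ such that it is at most $\log g-s$.
All these choices depend only on $\beta_1$.

If $\mathcal G_m\le gR_m^{-t}$ for all $m<n$, which is an empty hypothesis for $n=0$, then Lemma~\ref{Lem:Step} gives
\begin{equation}
\mathcal G_n\le(R_n/R_0)^{-t}\,ge^{-s}=gR_n^{-t}.
\end{equation}
This bound therefore holds for all $n$.
Apply it with $f=1$ and the largest $n$ such that $2R_n\le|x-y|$.
Since $R_n\ge(|x-y|/2)^{1/2}$, Theorem~\ref{Thm:XY} follows; distances below $2R_0$ are absorbed in the constant.

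\end{document}
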